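\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[bookmarks,bookmarksnumbered]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathbb B}
\newcommand{\M}{\mathbb M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\tmin}{\otimes_{\min}}
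\newcommand{\tmax}{\otimes_{\max}}

\begin{document}

\title[The local lifting property for tensor products]
{Failure of the local lifting property for all\\ tensor products of non-nuclear C$^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a tensor product of two non-zero C$^*$-algebras, with respect to any C$^*$-norm, has the local lifting property if and only if one factor is nuclear and the other has the local lifting property. The same holds for the lifting property of separable C$^*$-algebras. This extends the recent theorem of Ioana, Roydor and Ma on $C^*(\F_2\times\F_2)$. In particular, the local lifting property fails for $C^*(\F_2)\tmin C^*(\F_2)$, and for the full C$^*$-algebra of every group containing two commuting non-amenable subgroups. The method also shows that $C^*_r(\F_2)$ detects nuclearity, and that exact C$^*$-algebras with the local lifting property are nuclear.
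\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

A C$^*$-algebra has the lifting property (LP) if its completely positive contractions into quotient C$^*$-algebras can be lifted, and the local lifting property (LLP) if they can be lifted on finite-dimensional pieces. Kirchberg \cite{Kir93} showed that the LLP of $A$ amounts to the uniqueness of the C$^*$-norm on $A\odot\B(\ell^2)$. We refer to \cite{Oz04,Pis20} for the general theory. The purpose of this paper is to determine which tensor products have these properties.

The basic examples with the LP are the separable nuclear C$^*$-algebras \cite{CE76} and the full C$^*$-algebras of countable free groups \cite{Kir94}. Many more groups are treated in \cite{FFW26}. Both properties survive tensoring with a nuclear C$^*$-algebra, assumed separable in the case of the LP. On the negative side, the LLP fails for $\B(\ell^2)$ \cite{JP95} and for the full C$^*$-algebras of various groups with property (T) or relative property (T) \cite{Tho10,ISW20}.

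Ozawa asked in \cite[Section~3]{Oz04} whether the maximal tensor product preserves the LLP. This was settled recently by Ioana \cite{Ioa26}, Roydor \cite{Roy26a} and Ma \cite{Ma26}, who proved independently that
\[
C^*(\F_2\times\F_2)=C^*(\F_2)\tmax C^*(\F_2)
\]
fails the LLP. It follows that the LLP fails for every group containing $\F_2\times\F_2$. Our main result shows that neither the free groups nor the choice of the norm matter. A tensor product has the LLP only in the previously known cases.

\begin{main}\label{main}
Let $A$ and $B$ be non-zero C$^*$-algebras and let $\alpha$ be any C$^*$-norm on $A\odot B$. Then $A\otimes_\alpha B$ has the LLP if and only if one of $A,B$ is nuclear and the other has the LLP. If $A$ and $B$ are separable, the same statement holds for the LP.
\end{main}

Thus $C^*(\F_2)\tmin C^*(\F_2)$ fails the LLP, and so the minimal tensor product preserves neither property. Theorem~\ref{main} also characterizes nuclearity: $A$ is nuclear if and only if $A\tmax C^*(\F_2)$ has the LLP, if and only if $A\tmin A$ has the LLP. For groups we obtain the following.

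\begin{mcor}\label{groups}
If a countable group $\Gamma$ contains two commuting non-amenable subgroups, then $C^*(\Gamma)$ fails the LLP. For countable groups $\Gamma_1,\Gamma_2$, the algebra $C^*(\Gamma_1\times\Gamma_2)$ has the LLP (respectively, the LP) if and only if one of the groups is amenable and the full C$^*$-algebra of the other has the LLP (respectively, the LP).
\end{mcor}

The subgroups need not contain $\F_2$, and they are not assumed to be residually finite or hyperlinear. For instance, Corollary~\ref{groups} applies to the product of two free Burnside groups of rank at least two and large odd exponent, since these are non-amenable \cite{Ad83}.

Roydor proved in addition that $C^*(\F_2\times\F_2)$ does not locally embed into $C^*(\F_\infty)$ \cite[Theorem~C]{Roy26a}, which is stronger than failure of the LLP. This too is an instance of a general fact.

\begin{main}\label{embedding}
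Let $A$ and $B$ be C$^*$-algebras with the LLP and let $\alpha$ be any C$^*$-norm on $A\odot B$. Then $A\otimes_\alpha B$ locally embeds into $C^*(\F_\infty)$ if and only if $A$ or $B$ is nuclear.
\end{main}

Some assumption on $A$ and $B$ is needed here, because $C^*_r(\F_2)\tmin C^*_r(\F_2)$ is exact and hence locally embeds into $C^*(\F_\infty)$.

One step in the proof of Theorem~\ref{main} concerns a single non-nuclear C$^*$-algebra. It has the following consequence.

\begin{main}\label{detect}
For a C$^*$-algebra $A$, the following are equivalent:
\begin{enumerate}[label=(\arabic*)]
\item $A$ is nuclear.
\item The minimal and maximal norms on $A\odot C^*_r(\F_2)$ coincide.
\item $A$ is exact and has the LLP.
\end{enumerate}
\end{main}

For QWEP algebras, the implication (3)$\Rightarrow$(1) follows from \cite{Kir93}. It would therefore have been a consequence of Kirchberg's QWEP conjecture, which was disproved in \cite{JNVWY20}. To our knowledge, the general case is new.

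\subsection*{Comments on the proof of Theorem~\ref{main}}
Suppose that a C$^*$-algebra $C$ with the LLP acts on a Hilbert space and commutes with the von Neumann algebra of a group $\Lambda$. Then norms on that space are bounded by the corresponding norms in \emph{every} matrix model of $\Lambda$ (Lemma~\ref{inequality}). We violate this bound for $C=A\otimes_\alpha B$ and $\Lambda=G\times G$, where $G$ is a free group of large rank. There are three ingredients.

First, we construct two tuples of almost commuting unitary matrices which satisfy a norm estimate after being tensored with any two commuting tuples of contractions (Proposition~\ref{estimate}). The proof uses only a bound on return probabilities in an expander and a commutator identity involving a Hadamard matrix. The estimate has content only where the resulting operators have almost invariant vectors.

Second, we show that every non-nuclear C$^*$-algebra $A$ has a representation which commutes with $L(G)$ and in which $A\odot\C G$ sees the representation $\rho$ of $G$ with coefficient $z^{|g|}$ (Proposition~\ref{commuting}). The parameter $z$ lies above the threshold at which $\rho$ ceases to be tempered, but it is small. So $\rho$ is far from having almost invariant vectors.

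Third, we close this gap by functional calculus. Since $\rho$ is not tempered on a free factor of $G$, we can replace the remaining generators by contractions in $C^*(G)$ which have the same degree, for a suitable grading, and which fix a common vector (Lemma~\ref{homogeneous}). The last two steps play the role that the Gaboriau--Lyons theorem \cite{GL09} plays in ergodic theory, and were suggested by it, although that theorem is not used.

\subsection*{Relation to earlier work}
The block form of our matrices, with expanders on two tensor factors controlling unitaries on a third, is due to Ioana \cite{Ioa21}. It is used in all of \cite{Ioa26,Roy26a,Ma26}, and Ma's version uses permutation expanders, as ours does. In place of the Walsh deformation of those papers we use Voiculescu's unitaries \cite{Voi83}. This is in the spirit of the obstructions from projective representations in \cite{ISW20}. Our proof does not rely on the theorem for $\F_2\times\F_2$. Tensoring a matrix model with regular representations of finite quotients, so as to obtain the canonical trace, appears in \cite{Roy26a}. The representation $\rho$ comes from \cite{Haa79}, and its structure was studied in \cite{PS86}.

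Section~2 collects known facts and proves two lemmas. The matrices are constructed in Section~3, the other two ingredients are in Section~4, and the main results are proved in Section~5.

\section{Preliminaries}

\subsection{Notation}
We write $\odot$ for the algebraic tensor product, and abbreviate ``contractive completely positive'' to c.c.p. Representations of a C$^*$-algebra $A$ are non-degenerate and are extended to the unitization $\widetilde A$, where $\widetilde A=A$ if $A$ is unital. If $\Phi:A\to\B(\cK)$ and $\Psi:B\to\B(\cK)$ are c.c.p. maps whose ranges commute, then $\Phi\cdot\Psi:a\otimes b\mapsto\Phi(a)\Psi(b)$ is contractive on $A\tmax B$ \cite[Theorem~3.5.3]{BO08}.

Let $\Lambda$ be a countable group with left regular representation $\lambda$. We regard $\Lambda$ as a subset of $C^*(\Lambda)$, and extend unitary representations of $\Lambda$ to $C^*(\Lambda)$. A unitary representation $\beta$ is called \emph{normal} if it is contained in a multiple of $\lambda$, that is, if it extends to a normal representation of the group von Neumann algebra $L(\Lambda)$. By Godement's theorem \cite[Theorem~13.8.6]{Dix77}, a vector $\xi$ such that $g\mapsto\langle\beta(g)\xi,\xi\rangle$ is square summable generates a subrepresentation contained in $\lambda$. Hence $\beta$ is normal whenever it is generated by such vectors.

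\subsection{The local lifting property}
\begin{definition}
A unital C$^*$-algebra $C$ has the \emph{LP} if each unital completely positive map from $C$ to a quotient of a unital C$^*$-algebra admits a unital completely positive lift. It has the \emph{LLP} if such lifts exist on each finite-dimensional operator subsystem of $C$. A non-unital algebra has one of these properties if its unitization does.

A C$^*$-algebra $C$ \emph{locally embeds into $C^*(\F_\infty)$} if, for every $\eps>0$, each finite-dimensional subspace of $C$ is completely $(1+\eps)$-isomorphic to a subspace of $C^*(\F_\infty)$.
\end{definition}

We use the following known facts.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} $C$ has the LLP if and only if $C\tmin\B(\ell^2)=C\tmax\B(\ell^2)$ \cite{Kir93}.
\item\label{L2} $C\subset\B(\cH)$ locally embeds into $C^*(\F_\infty)$ if and only if the norm of $\B(\cH)\tmax\B(\ell^2)$ restricts to the minimal norm on $C\odot\B(\ell^2)$; see \cite[Theorem~4.5]{JP95} and \cite[Proposition~1.1]{Roy26b}. In particular, the LLP implies local embeddability.
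\item\label{L3} Let $A\neq0$ be nuclear. Then $A\otimes B$ has the LLP if and only if $B$ does. The same holds for the LP if $A$ and $B$ are separable. Indeed, the identity of $B$ factors through $A\otimes B$ by c.c.p. maps, and the identity of $A\otimes B$ factors approximately through the algebras $\M_n(B)$; see \cite[Section~2]{Kir93} and \cite[Section~3]{Oz04}.
\item\label{L4} The LLP passes from $C^*(\Gamma)$ to $C^*(\Gamma_0)$ for every subgroup $\Gamma_0<\Gamma$ \cite[Remark~1.2]{ISW20}.
\end{enumerate}

\subsection{Matrix models}
A \emph{matrix model} of $\Lambda$ is a sequence of maps $\Theta_m:\Lambda\to\cU(\M_{k_m})$ such that
\[
\|\Theta_m(gh)-\Theta_m(g)\Theta_m(h)\|\longrightarrow0\quad(g,h\in\Lambda),
\qquad
\tau(\Theta_m(g))\longrightarrow0\quad(g\neq e),
\]
where $\tau$ is the normalized trace. If $\Lambda$ is residually finite, the regular representations of a suitable sequence of finite quotients form a matrix model consisting of homomorphisms.

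Given a matrix model, put $\mathcal B=\prod_m\M_{k_m}$ and let $\mathcal B/\mathcal J$ be the tracial ultraproduct along a free ultrafilter. The model induces a trace-preserving embedding $L(\Lambda)\subset\mathcal B/\mathcal J$, and there is a conditional expectation onto $L(\Lambda)$. For every normal representation $\beta$ we therefore get a unital completely positive map
\begin{equation}\label{Psi}
\Psi:\mathcal B\longrightarrow\mathcal B/\mathcal J\longrightarrow L(\Lambda)\longrightarrow\beta(\Lambda)'',
\qquad \Psi\big((\Theta_m(g))_m\big)=\beta(g).
\end{equation}

\begin{lemma}\label{inequality}
Let $\pi:C\to\B(\cK)$ be a representation of a C$^*$-algebra, and let $\beta:\Lambda\to\cU(\cK)$ be a normal representation commuting with $\pi$. Assume one of the following:
\begin{enumerate}[label=(\alph*)]
\item $C$ has the LLP.
\item $C$ locally embeds into $C^*(\F_\infty)$, and $\pi\cdot\beta$ is continuous on $C\tmin C^*(\Lambda)$.
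\end{enumerate}
Then, for every matrix model $(\Theta_m)$ of $\Lambda$ and every finitely supported family $(c_g)_{g\in\Lambda}$ in $C$,
\begin{equation}\label{main-inequality}
\Big\|\sum_g\pi(c_g)\beta(g)\Big\|
\leq\limsup_{m\to\infty}\Big\|\sum_gc_g\otimes\Theta_m(g)\Big\|.
\end{equation}
\end{lemma}

\begin{proof}
In case (a), put $C_1=C$ and $\Phi=\pi$. In case (b), choose an embedding $C\subset C_1=\B(\cH)$. By Arveson's extension theorem and a multiplicative domain argument \cite[Proposition~3.6.5]{BO08}, $\pi$ extends to a c.c.p. map $\Phi:C_1\to\beta(\Lambda)'$. In both cases, by \ref{L1} or \ref{L2}, the norm of $C_1\tmax\B(\ell^2)$ restricts to the minimal norm on $C\odot\B(\ell^2)$.

Embed $\mathcal B$ block-diagonally in $\B(\ell^2)$. Composing with the conditional expectation onto $\mathcal B$, we extend the map $\Psi$ from \eqref{Psi} to $\B(\ell^2)$. Then $\Phi\cdot\Psi$ is contractive on $C_1\tmax\B(\ell^2)$. Applying it to $\sum_gc_g\otimes(\Theta_m(g))_m$ gives \eqref{main-inequality} with $\sup_m$ in place of $\limsup_m$. Since every tail of a matrix model is a matrix model, \eqref{main-inequality} follows.
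\end{proof}

\subsection{Non-injective von Neumann algebras}
For an operator $w$ on $\cH$, let $\overline w$ be the corresponding operator on the conjugate space $\overline\cH$. We use Haagerup's form \cite[Lemma~2.2]{Haa85} of Connes' criterion for injectivity \cite{Co76}: if a finite von Neumann algebra $Q$ is not injective, then there are a non-zero central projection $p\in Q$ and unitaries $v_1,\ldots,v_r\in Qp$ such that
\begin{equation}\label{haagerup}
\Big\|\sum_{i=1}^rv_i\otimes\overline{v_i}\Big\|_{\min}<r.
\end{equation}
The next lemma removes the finiteness assumption, by standard arguments.

\begin{lemma}\label{noninjective}
Let $N$ be a non-injective von Neumann algebra. There is an integer $D_0\geq1$ such that, for every positive multiple $D$ of $D_0$, there are a normal unital representation $\phi:N\to\B(\cH)$, unitaries $u_1,\ldots,u_D\in N$ and $w_1,\ldots,w_D\in\phi(N)'$, and unit vectors $\xi_\nu\in\cH$ satisfying
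\[
\lim_\nu\|\phi(u_i)w_i\xi_\nu-\xi_\nu\|=0\quad(1\leq i\leq D),
\qquad
\Big\|\sum_{i=1}^Dw_i\otimes\overline{w_i}\Big\|\leq\frac D{32}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1. A finite subalgebra.}
We first find a projection $q\in N$, a finite non-injective von Neumann subalgebra $Q\subset qNq$ with unit $q$, and a conditional expectation $E:qNq\to Q$, not necessarily normal.

If the finite direct summand of $N$ is not injective, let $Q$ be this summand. Otherwise the properly infinite summand $N_\infty$ is not injective. Let $\widehat N$ be its continuous core. By Takesaki's theory \cite[Chapters~X and XII]{Ta03}, $\widehat N$ is semifinite and is the fixed point algebra of an action of $\R$ on $N_\infty\overline\otimes\B(L^2(\R))$. Moreover, $N_\infty$ is the fixed point algebra of the dual action on $\widehat N$. Averaging with an invariant mean gives conditional expectations
\[
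N_\infty\overline\otimes\B(L^2(\R))\longrightarrow\widehat N\longrightarrow N_\infty.
\]
The second one shows that $\widehat N$ is not injective. The finite projections of $\widehat N$ increase to $1$, so $Q=q\widehat Nq$ is not injective for some finite projection $q\in\widehat N$. Since $N_\infty$ is properly infinite, we may identify $N_\infty\overline\otimes\B(L^2(\R))$ with $N_\infty$. We then let $E$ be the restriction of the first expectation.

\smallskip
\noindent\emph{Step 2. The unitaries.}
After cutting by a non-zero central projection of $Q$, we have unitaries in $Q$ satisfying \eqref{haagerup}. Replace them by their $D_0=r^k$ products of length $k$, with $k$ large, and then repeat this list $D/D_0$ times. We obtain unitaries $v_1,\ldots,v_D\in Q$ with $\|\sum_iv_i\otimes\overline{v_i}\|_{\min}\leq D/32$. Put $u_i=v_i+1-q\in\cU(N)$.

Let $\tau$ be a tracial state on $Q$. The state $x\mapsto\tau(E(qxq))$ on $N$ is invariant under every $\Ad(u_i)$. It is a weak$^*$ limit of normal states which take the value $1$ at $q$. By Day's convexity argument, there are normal states $\varphi_\nu$ on $N$ with $\varphi_\nu(q)=1$ and $\|\varphi_\nu\circ\Ad(u_i^*)-\varphi_\nu\|\to0$ for all $i$.

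\smallskip
\noindent\emph{Step 3. The vectors.}
Let $L^2(N)$ be the standard form \cite{Haa75}, with conjugation $J$, and let $\xi_\nu$ be the vector in the positive cone which represents $\varphi_\nu$. The vector $u_iJu_iJ\xi_\nu$ lies in the cone and represents $\varphi_\nu\circ\Ad(u_i^*)$. Therefore
\[
\|u_iJu_iJ\xi_\nu-\xi_\nu\|^2\leq\|\varphi_\nu\circ\Ad(u_i^*)-\varphi_\nu\|\longrightarrow0.
\]
Since $q\xi_\nu=\xi_\nu=J\xi_\nu$, the vector $\xi_\nu$ lies in the $N$-invariant subspace $\cH=JqJL^2(N)$. Let $\phi$ be the representation of $N$ on $\cH$, and put $w_i=Ju_iJ|_\cH=Jv_iJ|_\cH$. The map $x\mapsto JxJ|_\cH$ is a conjugate-linear $*$-homomorphism on $Q$. Hence $\|\sum_iw_i\otimes\overline{w_i}\|\leq\|\sum_iv_i\otimes\overline{v_i}\|_{\min}\leq D/32$.
\end{proof}

\section{The finite matrix construction}\label{matrices}

\subsection{Two almost commuting tuples}
There are constants $d\geq1$ and $0<\mu<1$ such that, for each $n=4^m$, there are permutation matrices $\sigma_1,\ldots,\sigma_d\in\M_n$ for which
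\begin{equation}\label{expander}
S=\frac1{2d}\sum_{k=1}^d(\sigma_k+\sigma_k^*)
\end{equation}
has norm at most $\mu$ on the orthogonal complement of the constant vectors. One can use the Margulis--Gabber--Galil expanders on $(\mathbb Z/2^m\mathbb Z)^2$; see \cite[Theorem~8.2]{HLW06}. We fix $d$ and $\mu$ for the rest of the paper.

\begin{notation}\label{construction}
Let $m\geq3$, and put $n=4^m$ and $t=2\pi/m$.
\begin{enumerate}[label=(\arabic*)]
\item Let $(\epsilon_{ij})\in\M_n$ be the $2m$-th tensor power of $\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$. Its entries are $\pm1$ and its operator norm is $\sqrt n$.
\item Let $U,W\in\M_m$ be the clock and shift unitaries, with $UW=e^{\ii t}WU$. On $(\C^m)^{\otimes n}$, let $U_i$ be the copy of $U$ acting on the $i$-th factor, and let $W_j=W^{\epsilon_{1j}}\otimes\cdots\otimes W^{\epsilon_{nj}}$. Then
\begin{equation}\label{twisted}
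U_iW_j=e^{\ii t\epsilon_{ij}}W_jU_i,\qquad1\leq i,j\leq n.
\end{equation}
\item On $H_m=\C^n\otimes\C^n\otimes(\C^m)^{\otimes n}$, define unitaries
\begin{align*}
a_0&=\sum_{i=1}^ne_{ii}\otimes1\otimes U_i,&a_k&=\sigma_k\otimes1\otimes1\quad(1\leq k\leq d),\\
b_0&=\sum_{j=1}^n1\otimes e_{jj}\otimes W_j,&b_k&=1\otimes\sigma_k\otimes1\quad(1\leq k\leq d).
\end{align*}
\end{enumerate}
\end{notation}

The unitaries $a_k$ and $b_l$ commute unless $k=l=0$. By \eqref{twisted},
\begin{equation}\label{almost}
\|a_kb_l-b_la_k\|\leq t=2\pi/m,\qquad0\leq k,l\leq d.
\end{equation}

\subsection{The norm estimate}
Fix a continuous function $f:[-1,1]\to[0,1]$ which vanishes on $[-\mu^{1/4},\mu^{1/4}]$ and satisfies $f(1)=1$. For a tuple $x=(x_0,\ldots,x_d)$ of contractions in a C$^*$-algebra, define the contractions
\begin{equation}\label{Z}
\mathsf T(x)=\frac1{2d}\sum_{k=1}^d(x_k+x_k^*),
\qquad
\mathsf Z(x)=f(\mathsf T(x))\,x_0\,f(\mathsf T(x)).
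\end{equation}
These expressions are preserved by $*$-homomorphisms.

\begin{proposition}\label{estimate}
Let $X_0,\ldots,X_d$ and $Y_0,\ldots,Y_d$ be two tuples of contractions on a Hilbert space $\cL$ which generate commuting C$^*$-algebras. Write $X\otimes a=(X_k\otimes a_k)_{k=0}^d$ and $Y\otimes b=(Y_k\otimes b_k)_{k=0}^d$. Then
\[
\|\mathsf Z(X\otimes a)\,\mathsf Z(Y\otimes b)\|
\leq\delta_m:=\frac{4\mu^{-1/2}\,2^{-m/2}}{\sin(2\pi/m)}.
\]
In particular, the bound is independent of the two tuples and tends to $0$ as $m\to\infty$.
\end{proposition}

\begin{proof}
\emph{Step 1. Small diagonal entries.}
Consider the self-adjoint contraction
\[
T=\frac1{2d}\sum_{k=1}^d(X_k\otimes\sigma_k+X_k^*\otimes\sigma_k^*)\in\B(\cL)\otimes\M_n.
\]
Expand $T^{2\ell}$ as an average over words of length $2\ell$. The $X_k$ are contractions and the $\sigma_k$ have non-negative entries. So the diagonal entries of $T^{2\ell}$, which lie in $\B(\cL)$, satisfy
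\[
\|(T^{2\ell})_{ii}\|\leq(S^{2\ell})_{ii}\leq\frac1n+\mu^{2\ell},
\]
with $S$ as in \eqref{expander}. Let $\ell$ be the least positive integer with $\mu^{2\ell}\leq1/n$. Then $\mu^{2\ell}\geq\mu^2/n$. By the choice of $f$,
\[
f(T)^2\leq(\mu^{2\ell})^{-1/4}\,T^{2\ell}\leq\mu^{-1/2}n^{1/4}\,T^{2\ell}.
\]
Putting $\gamma=2\mu^{-1/2}n^{-3/4}$, we conclude that
\begin{equation}\label{diagonal}
(1\otimes e_{ii})f(T)^2(1\otimes e_{ii})\leq\gamma\,(1\otimes e_{ii}),\qquad1\leq i\leq n.
\end{equation}

\smallskip
\noindent\emph{Step 2. Row and column bounds.}
Let $P_i^0=f(T)(X_0\otimes e_{ii})f(T)$. By \eqref{diagonal},
\[
\sum_i(P_i^0)^*P_i^0\leq\gamma\,f(T)\Big(\sum_iX_0^*X_0\otimes e_{ii}\Big)f(T)\leq\gamma,
\]
and similarly $\sum_iP_i^0(P_i^0)^*\leq\gamma$. Define $Q_j^0$ in the same way from the tuple $Y$.

On $\cL\otimes H_m$, let $P_i^0$ act on $\cL$ and the first copy of $\C^n$, and let $Q_j^0$ act on $\cL$ and the second copy. With this convention $P_i^0$ and $Q_j^0$ commute. Put $P_i=P_i^0\otimes U_i$ and $Q_j=Q_j^0\otimes W_j$. Then
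\[
\sum_iP_i=\mathsf Z(X\otimes a),\qquad\sum_jQ_j=\mathsf Z(Y\otimes b),
\]
and each of $\sum_iP_i^*P_i$, $\sum_iP_iP_i^*$, $\sum_jQ_j^*Q_j$, $\sum_jQ_jQ_j^*$ is at most $\gamma$. Each of the two sums below is the product of a row, a scalar matrix of norm $\sqrt n$ and a column. Hence
\begin{equation}\label{hadamard}
\Big\|\sum_{i,j}\epsilon_{ij}P_iQ_j\Big\|\leq\gamma\sqrt n,
\qquad
\Big\|\sum_{i,j}\epsilon_{ij}Q_jP_i\Big\|\leq\gamma\sqrt n.
\end{equation}

\smallskip
\noindent\emph{Step 3. The commutator identity.}
By \eqref{twisted}, $Q_jP_i=(\cos t-\ii\,\epsilon_{ij}\sin t)P_iQ_j$. Multiplying by $\epsilon_{ij}$ and summing gives
\[
\ii\sin t\,\sum_{i,j}P_iQ_j
=\cos t\sum_{i,j}\epsilon_{ij}P_iQ_j-\sum_{i,j}\epsilon_{ij}Q_jP_i.
\]
By \eqref{hadamard}, $\|\sum_{i,j}P_iQ_j\|\leq2\gamma\sqrt n/\sin t$. This bound equals $\delta_m$, because $n^{-1/4}=2^{-m/2}$.
\end{proof}

\section{Free groups and non-nuclear C$^*$-algebras}\label{free}

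\subsection{Haagerup's representation}
\begin{notation}\label{group}
Let $D\geq32(d+1)$ be an integer.
\begin{enumerate}[label=(\arabic*)]
\item $G$ is the free group on $s_1,\ldots,s_D,g_0,\ldots,g_d$, with word length $|\cdot|$. We write $G=G_0*F$, where $G_0=\langle s_1,\ldots,s_D\rangle$ and $F=\langle g_0,\ldots,g_d\rangle$.
\item $\kappa:G\to F$ is the homomorphism which is trivial on $G_0$ and is the identity on $F$. For $x\in F$, let $C^*(G)_x$ be the closed linear span of $\kappa^{-1}(x)$ in $C^*(G)$. Then $C^*(G)_e$ is a unital C$^*$-subalgebra, $C^*(G)_xC^*(G)_{x'}\subset C^*(G)_{xx'}$ and $C^*(G)_x^*=C^*(G)_{x^{-1}}$.
\item Put $z=2/\sqrt D<1$. The function $g\mapsto z^{|g|}$ is positive definite on $G$ \cite[Lemma~1.2]{Haa79}. Let $\rho:G\to\cU(\cH_\rho)$ be its GNS representation, with cyclic unit vector $\Omega$.
\item Put $\Delta=\sum_{i=1}^D(s_i+s_i^{-1})\in\C G_0$.
\end{enumerate}
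\end{notation}

By Kesten's theorem \cite{Kes59}, $\Delta$ has norm $2\sqrt{2D-1}$ in the regular representation of $G_0$, and hence in that of $G$. On the other hand,
\begin{equation}\label{supercritical}
\langle\rho(\Delta)\Omega,\Omega\rangle=2Dz=4\sqrt D>2\sqrt{2D-1}.
\end{equation}

\begin{lemma}\label{homogeneous}
There are a rank-one projection $P$ on $\cH_\rho$ and contractions $h_k\in C^*(G)_{g_k}$ such that $\rho(h_k)=P$ for all $0\leq k\leq d$.
\end{lemma}

\begin{proof}
Let $p\in C^*(G_0)\subset C^*(G)_e$ be the positive part of $\Delta-2\sqrt{2D-1}$. Then $p$ vanishes in the regular representation of $G_0$. By \eqref{supercritical}, the vector $\zeta=\rho(p)\Omega$ is non-zero.

Let $\cH_0$ be the closed span of $\rho(G_0)\Omega$, and let $E_0$ be the projection onto $\cH_0$. We claim that $\rho(p)=E_0\rho(p)E_0$. For a reduced word $x\in G$ whose first letter is one of the $g_k^{\pm1}$, put
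\[
\Omega_x=\rho(x)\Omega-z^{|x|}\Omega.
\]
For $g\in G_0$ we have $|g^{-1}x|=|g|+|x|$, so $\langle\Omega_x,\rho(g)\Omega\rangle=0$. Thus $\Omega_x\perp\cH_0$. If moreover $g\neq e$, then $|x^{-1}gx|=|g|+2|x|$, and so
\[
\langle\rho(g)\Omega_x,\Omega_x\rangle
=\langle\rho(g)\Omega_x,\rho(x)\Omega\rangle
=z^{|g|+2|x|}-z^{|x|}z^{|g|+|x|}=0.
\]
Hence $G_0$ acts on the closed span of $\rho(G_0)\Omega_x$ by its regular representation, and $\rho(p)$ vanishes there. Every element of $G\setminus G_0$ has the form $gx$ with $g\in G_0$ and $x$ as above. So these subspaces span $\cH_0^\perp$, and the claim follows.

For $g,g'\in G_0$, we have $\langle\rho(g_k)\rho(g)\Omega,\rho(g')\Omega\rangle=z^{|g|+1+|g'|}$. This means that $E_0\rho(g_k)E_0=z\langle\,\cdot\,,\Omega\rangle\Omega$. By the claim, the element $y_k=pg_kp\in C^*(G)_{g_k}$ satisfies
\[
\rho(y_k)=z\langle\,\cdot\,,\zeta\rangle\zeta=cP,
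\]
where $P$ is the projection onto $\C\zeta$ and $c=z\|\zeta\|^2>0$. Since $|y_k|\in C^*(G)_e$, the element $h_k=y_k\max(c,|y_k|)^{-1}$ belongs to $C^*(G)_{g_k}$. It is a contraction, and $\rho(h_k)=P$.
\end{proof}

We now combine this lemma with the matrices of Section~\ref{matrices}.

\begin{proposition}\label{model}
There are a contraction $y\in C^*(G)$ with $\|\rho(y)\|=1$ and, for each $m\geq3$, unitary representations $\Theta_m^1,\Theta_m^2$ of $G$ on a common finite-dimensional space, such that:
\begin{enumerate}[label=(\arabic*)]
\item The maps $\Theta_m(g,g')=\Theta_m^1(g)\Theta_m^2(g')$ form a matrix model of $G\times G$.
\item For any two commuting unitary representations $u,v$ of $G$ on a Hilbert space,
\[
\|(u\otimes\Theta_m^1)(y)\,(v\otimes\Theta_m^2)(y)\|\leq\delta_m.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $h=(h_0,\ldots,h_d)$ be given by Lemma~\ref{homogeneous}, and put $y=\mathsf Z(h)$. Then $\rho(\mathsf T(h))=P$ and $f(P)=P$, so $\rho(y)=P$.

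Let $(\lambda_m)$ be a matrix model of $G$ consisting of regular representations of finite quotients. Let $a,b:F\to\cU(H_m)$ be the representations with $a(g_k)=a_k$ and $b(g_k)=b_k$. Define
\[
\Theta_m^1(g)=\lambda_m(g)\otimes1\otimes a(\kappa(g)),
\qquad
\Theta_m^2(g)=1\otimes\lambda_m(g)\otimes b(\kappa(g)).
\]
By \eqref{almost}, the commutator of $\Theta_m^1(g)$ and $\Theta_m^2(g')$ has norm at most $2\pi|g||g'|/m$. Also $|\tau(\Theta_m(g,g'))|\leq|\tau(\lambda_m(g))\,\tau(\lambda_m(g'))|$, which tends to $0$ unless $g=g'=e$. This proves (1).

For (2), put $X_k=(u\otimes\lambda_m\otimes1)(h_k)$ and $Y_k=(v\otimes1\otimes\lambda_m)(h_k)$. These are contractions, and the two tuples generate commuting C$^*$-algebras. Because $h_k$ lies in the closed span of $\kappa^{-1}(g_k)$, we have
\[
(u\otimes\Theta_m^1)(h_k)=X_k\otimes a_k,
\qquad
(v\otimes\Theta_m^2)(h_k)=Y_k\otimes b_k.
\]
Thus $(u\otimes\Theta_m^1)(y)=\mathsf Z(X\otimes a)$ and $(v\otimes\Theta_m^2)(y)=\mathsf Z(Y\otimes b)$, and Proposition~\ref{estimate} applies.
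\end{proof}

\subsection{Representations commuting with a free group factor}
Non-nuclearity enters the argument only through the next result.

\begin{proposition}\label{commuting}
Let $A$ be a C$^*$-algebra with a non-nuclear quotient $A_0$, possibly $A_0=A$. There is an integer $D_1\geq32(d+1)$ such that the following holds for every positive multiple $D$ of $D_1$, with $G$ and $\rho$ as in Notation~\ref{group}.

There are a representation $\pi:A\to\B(\cK)$ which factors through $A_0$ and a normal representation $\beta:G\to\cU(\cK)$ which commutes with $\pi$, with the following property. For every $y=\sum_gy(g)g\in\C G$ and $\eps>0$, there are a homomorphism $u:G\to\cU(\widetilde A)$ and a contraction $c\in A$ such that
\begin{equation}\label{lower}
\Big\|\sum_gy(g)\,\pi(cu(g))\,\beta(g)\Big\|>\|\rho(y)\|-\eps.
\end{equation}
\end{proposition}

\begin{proof}
Since $A_0$ is not nuclear, $N=A_0^{**}$ is not injective \cite{CE77}. Let $D_0$ be given by Lemma~\ref{noninjective} and put $D_1=32(d+1)D_0$. For a multiple $D$ of $D_1$, take $\phi,\cH,u_i,w_i,\xi_\nu$ from that lemma. Define homomorphisms $u^0:G\to\cU(N)$ and $w:G\to\cU(\phi(N)')$ by
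\[
u^0(s_i)=u_i,\qquad w(s_i)=w_i,\qquad u^0(g_k)=1,\qquad w(g_k)=1.
\]
On $\cK=\cH\otimes\cH_\rho$, let $\pi$ be the composition of $A\to A_0\subset N$ with $\phi\otimes1$, and let $\beta=w\otimes\rho$. Then $\pi$ and $\beta$ commute.

\smallskip
\noindent\emph{Step 1. The representation $\beta$ is normal.}
Let $R=\sum_sw(s)\otimes\overline{w(s)}$, where $s$ runs over the free generators of $G$ and their inverses. Then
\[
\|R\|\leq\frac{2D}{32}+2(d+1)\leq\frac D8,
\qquad\text{so}\qquad z^2\|R\|\leq\frac12.
\]
Let $\xi\in\cH$ be a unit vector. The number $\langle R^\ell(\xi\otimes\overline\xi),\xi\otimes\overline\xi\rangle$ is the sum of $|\langle w(g)\xi,\xi\rangle|^2$ over all words $g$ of length $\ell$, reduced or not. Therefore
\[
\sum_{g\in G}|\langle\beta(g)(\xi\otimes\Omega),\xi\otimes\Omega\rangle|^2
=\sum_{\ell\geq0}z^{2\ell}\sum_{|g|=\ell}|\langle w(g)\xi,\xi\rangle|^2
\leq\sum_{\ell\geq0}z^{2\ell}\|R\|^\ell\leq2.
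\]
Since $\beta(g)(\cH\otimes\Omega)=\cH\otimes\rho(g)\Omega$, the vectors $\xi\otimes\Omega$ generate $\beta$. Hence $\beta$ is normal.

\smallskip
\noindent\emph{Step 2. The lower bound.}
The map $g\mapsto\phi(u^0(g))w(g)$ is a unitary representation of $G$, and the vectors $\xi_\nu$ are almost invariant under it. Testing on the vectors $\xi_\nu\otimes\eta$, with $\eta\in\cH_\rho$, we get
\begin{equation}\label{lower-bidual}
\Big\|\sum_gy(g)\,\phi(u^0(g))w(g)\otimes\rho(g)\Big\|\geq\|\rho(y)\|.
\end{equation}
Write $u_i=\exp(\ii x_i)$ with $x_i\in N$ self-adjoint. By Kaplansky's density theorem, $\phi(x_i)\otimes1$ is the strong limit of the images under $\pi$ of a bounded net of self-adjoint elements of $A$. Send $s_i$ to the corresponding exponentials, and $g_k$ to $1$. This gives a net of homomorphisms $u:G\to\cU(\widetilde A)$ such that $\pi(u(g))\to\phi(u^0(g))\otimes1$ strongly for every $g\in G$. The image of an approximate unit of $A$ converges strongly to $1$. Since the norm is lower semicontinuous for the strong topology, \eqref{lower} follows from \eqref{lower-bidual}.
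\end{proof}

\section{Proofs of the main results}

We prove a statement which is slightly more general than Theorems~\ref{main} and~\ref{embedding} require. The extra generality is used for Corollary~\ref{groups}.

\begin{theorem}\label{obstruction}
Let $A$ and $B$ be C$^*$-algebras with non-nuclear quotients $A_0$ and $B_0$. Let $C$ be a quotient of $A\tmax B$ through which the canonical map $A\tmax B\to A_0\tmin B_0$ factors.
\begin{enumerate}[label=(\arabic*)]
\item $C$ does not have the LLP.
\item If $A=A_0$ and $B=B_0$ have the LLP, then $C$ does not locally embed into $C^*(\F_\infty)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Proposition~\ref{commuting} to $A$ and to $B$, with the same $D$. We obtain pairs $(\pi_1,\beta_1)$ on $\cK_1$ and $(\pi_2,\beta_2)$ on $\cK_2$. The representation $\pi_1\otimes\pi_2$ factors through $A_0\tmin B_0$, so it defines a representation $\pi$ of $C$ on $\cK_1\otimes\cK_2$. It commutes with the normal representation $\beta(g,g')=\beta_1(g)\otimes\beta_2(g')$ of $\Lambda=G\times G$. Let $y$ and $\Theta_m$ be given by Proposition~\ref{model}.

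\smallskip
\noindent\emph{Step 1. Inequality \eqref{main-inequality} fails.}
Choose $y'\in\C G$ with $\|y'\|\leq1$ and $\|y-y'\|\leq1/10$ in $C^*(G)$. Then $\|\rho(y')\|\geq9/10$. By \eqref{lower}, there are homomorphisms $u:G\to\cU(\widetilde A)$ and $v:G\to\cU(\widetilde B)$, and contractions $c\in A$ and $c'\in B$, such that both
\[
L_1=\sum_gy'(g)\pi_1(cu(g))\beta_1(g)
\quad\text{and}\quad
L_2=\sum_gy'(g)\pi_2(c'v(g))\beta_2(g)
\]
have norm greater than $4/5$. Let $c_{g,g'}\in C$ be the image of $y'(g)y'(g')\,cu(g)\otimes c'v(g')$. Then
\begin{equation}\label{left}
\Big\|\sum_{g,g'}\pi(c_{g,g'})\beta(g,g')\Big\|=\|L_1\otimes L_2\|>\frac{16}{25}.
\end{equation}

Now represent $C$ faithfully on a Hilbert space. This representation is the product of commuting representations of $A$ and $B$, which extend to $\widetilde A$ and $\widetilde B$. In this way $u$ and $v$ become commuting unitary representations of $G$, and
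\[
\sum_{g,g'}c_{g,g'}\otimes\Theta_m(g,g')
=(cc'\otimes1)\,(u\otimes\Theta_m^1)(y')\,(v\otimes\Theta_m^2)(y').
\]
Replacing both occurrences of $y'$ by $y$ changes the right side by at most $1/5$ in norm. By Proposition~\ref{model}(2),
\begin{equation}\label{right}
\limsup_{m\to\infty}\Big\|\sum_{g,g'}c_{g,g'}\otimes\Theta_m(g,g')\Big\|
\leq\lim_{m\to\infty}\delta_m+\frac15=\frac15.
\end{equation}
Together, \eqref{left} and \eqref{right} show that \eqref{main-inequality} fails. By Lemma~\ref{inequality}(a), this proves (1).

\smallskip
\noindent\emph{Step 2. Local embeddability.}
Assume that $A=A_0$ and $B=B_0$ have the LLP. Apply Lemma~\ref{inequality}(a) to $(\pi_1,\beta_1)$ and to a matrix model of $G$ consisting of homomorphisms. For such a model, the right side of \eqref{main-inequality} is at most the norm of $\sum_gc_g\otimes g$ in $A\tmin C^*(G)$. So $\pi_1\cdot\beta_1$ is continuous on $A\tmin C^*(G)$. Likewise, $\pi_2\cdot\beta_2$ is continuous on $B\tmin C^*(G)$. Hence $\pi\cdot\beta$ is continuous on
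\[
(A\tmin B)\tmin\big(C^*(G)\tmin C^*(G)\big),
\]
which is a quotient of $C\tmin C^*(\Lambda)$. Part (2) now follows from Step~1 and Lemma~\ref{inequality}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If neither $A$ nor $B$ is nuclear, apply Theorem~\ref{obstruction}(1) with $A_0=A$, $B_0=B$ and $C=A\otimes_\alpha B$. It shows that $C$ fails the LLP, and hence the LP. If one of the algebras is nuclear, then $A\odot B$ has a unique C$^*$-norm and the statement is \ref{L3}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{groups}]
Recall that a discrete group is amenable if and only if its full C$^*$-algebra is nuclear \cite{La73}. The second assertion is therefore Theorem~\ref{main} for $C^*(\Gamma_1)\tmax C^*(\Gamma_2)$.

For the first, let $\Gamma_1,\Gamma_2<\Gamma$ be commuting non-amenable subgroups. The group $Z=\Gamma_1\cap\Gamma_2$ is central in $\Gamma_1\Gamma_2$. Hence $\Gamma_1/Z$ and $\Gamma_2/Z$ are non-amenable, and $\Gamma_1\Gamma_2/Z\cong\Gamma_1/Z\times\Gamma_2/Z$. We thus have canonical surjections
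\[
C^*(\Gamma_1)\tmax C^*(\Gamma_2)\longrightarrow C^*(\Gamma_1\Gamma_2)\longrightarrow C^*(\Gamma_1/Z)\tmin C^*(\Gamma_2/Z).
\]
By Theorem~\ref{obstruction}(1), $C^*(\Gamma_1\Gamma_2)$ fails the LLP. By \ref{L4}, so does $C^*(\Gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{embedding}]
If $A$ or $B$ is nuclear, then $A\otimes_\alpha B$ has the LLP by \ref{L3}, and so it locally embeds into $C^*(\F_\infty)$ by \ref{L2}. The converse is Theorem~\ref{obstruction}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{detect}]
It is standard that (1) implies (2) and (3). Suppose that $A$ is not nuclear, and take $G,\pi,\beta$ from Proposition~\ref{commuting}.

We first note that $\pi\cdot\beta$ is not continuous on $A\tmin C^*_r(G)$. By \eqref{supercritical} and \eqref{lower} with $y=\Delta$, there are a homomorphism $u:G\to\cU(\widetilde A)$ and a contraction $c\in A$ such that $\pi\cdot\beta$ sends
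\[
(c\otimes1)(u\otimes\lambda)(\Delta)\in A\odot C^*_r(G)
\]
to an operator of norm greater than $2\sqrt{2D-1}$. By Fell's absorption principle and Kesten's theorem, this element has minimal norm at most $2\sqrt{2D-1}$.

Suppose that (2) holds. Since $G$ embeds in $\F_2$, there is a conditional expectation from $C^*_r(\F_2)$ onto $C^*_r(G)$. It follows that $A\tmin C^*_r(G)=A\tmax C^*_r(G)$. Since $\beta$ is normal, $\pi\cdot\beta$ is continuous on this algebra, a contradiction.

Suppose that (3) holds. Choose a matrix model of $G$, and let $\mathcal B$, $\mathcal J$ and $\Psi$ be as in \eqref{Psi}. As in the proof of Lemma~\ref{inequality}, the LLP implies that $\pi\cdot\Psi$ is contractive on $A\tmin\mathcal B$. This map vanishes on $A\tmin\mathcal J$. By exactness of $A$, it descends to a contraction on $A\tmin(\mathcal B/\mathcal J)$. Its restriction to $A\tmin C^*_r(G)$ is $\pi\cdot\beta$, which is again a contradiction.
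\end{proof}

{\small
\begin{thebibliography}{JNVWY20}

\bibitem[Ad83]{Ad83} S. I. Adyan, \emph{Random walks on free periodic groups}, Math. USSR-Izv. \textbf{21} (1983), 425--434.

\bibitem[BO08]{BO08} N. P. Brown and N. Ozawa, \emph{C$^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem[CE76]{CE76} M.-D. Choi and E. G. Effros, \emph{The completely positive lifting problem for C$^*$-algebras}, Ann. of Math. \textbf{104} (1976), 585--609.

\bibitem[CE77]{CE77} M.-D. Choi and E. G. Effros, \emph{Nuclear C$^*$-algebras and injectivity: the general case}, Indiana Univ. Math. J. \textbf{26} (1977), 443--446.

\bibitem[Co76]{Co76} A. Connes, \emph{Classification of injective factors}, Ann. of Math. \textbf{104} (1976), 73--115.

\bibitem[Dix77]{Dix77} J. Dixmier, \emph{C$^*$-algebras}, North-Holland, 1977.

\bibitem[FFW26]{FFW26} F. Fournier-Facio and R. Willett, \emph{The local lifting property, property FD, and stability of approximate representations}, arXiv:2603.18456.

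\bibitem[GL09]{GL09} D. Gaboriau and R. Lyons, \emph{A measurable-group-theoretic solution to von Neumann's problem}, Invent. Math. \textbf{177} (2009), 533--540.

\bibitem[Haa75]{Haa75} U. Haagerup, \emph{The standard form of von Neumann algebras}, Math. Scand. \textbf{37} (1975), 271--283.

\bibitem[Haa79]{Haa79} U. Haagerup, \emph{An example of a non nuclear C$^*$-algebra, which has the metric approximation property}, Invent. Math. \textbf{50} (1979), 279--293.

\bibitem[Haa85]{Haa85} U. Haagerup, \emph{Injectivity and decomposition of completely bounded maps}, Lecture Notes in Math. 1132, Springer, 1985, 170--222.

\bibitem[HLW06]{HLW06} S. Hoory, N. Linial and A. Wigderson, \emph{Expander graphs and their applications}, Bull. Amer. Math. Soc. \textbf{43} (2006), 439--561.

\bibitem[Ioa21]{Ioa21} A. Ioana, \emph{Almost commuting matrices and stability for product groups}, arXiv:2108.09589.

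\bibitem[Ioa26]{Ioa26} A. Ioana, \emph{Failure of the local lifting property for the full group C$^*$-algebra of $\F_2\times\F_2$}, arXiv:2611.36797.

\bibitem[ISW20]{ISW20} A. Ioana, P. Spaas and M. Wiersma, \emph{Cohomological obstructions to lifting properties for full C$^*$-algebras of property (T) groups}, Geom. Funct. Anal. \textbf{30} (2020), 1402--1438.

\bibitem[JNVWY20]{JNVWY20} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, \emph{$\mathrm{MIP}^*=\mathrm{RE}$}, arXiv:2001.04383.

\bibitem[JP95]{JP95} M. Junge and G. Pisier, \emph{Bilinear forms on exact operator spaces and $B(H)\otimes B(H)$}, Geom. Funct. Anal. \textbf{5} (1995), 329--363.

\bibitem[Kes59]{Kes59} H. Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. \textbf{92} (1959), 336--354.

\bibitem[Kir93]{Kir93} E. Kirchberg, \emph{On non-semisplit extensions, tensor products and exactness of group C$^*$-algebras}, Invent. Math. \textbf{112} (1993), 449--489.

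\bibitem[Kir94]{Kir94} E. Kirchberg, \emph{Commutants of unitaries in UHF algebras and functorial properties of exactness}, J. Reine Angew. Math. \textbf{452} (1994), 39--77.

\bibitem[La73]{La73} E. C. Lance, \emph{On nuclear C$^*$-algebras}, J. Funct. Anal. \textbf{12} (1973), 157--176.

\bibitem[Ma26]{Ma26} Y. Ma, \emph{Failure of the local lifting property for the product of two free groups}, arXiv:2612.03988.

\bibitem[Oz04]{Oz04} N. Ozawa, \emph{About the QWEP conjecture}, Internat. J. Math. \textbf{15} (2004), 501--530.

\bibitem[Pis20]{Pis20} G. Pisier, \emph{Tensor products of C$^*$-algebras and operator spaces: the Connes--Kirchberg problem}, Cambridge Univ. Press, 2020.

\bibitem[PS86]{PS86} T. Pytlik and R. Szwarc, \emph{An analytic family of uniformly bounded representations of free groups}, Acta Math. \textbf{157} (1986), 287--309.

\bibitem[Roy26a]{Roy26a} J. Roydor, \emph{$C^*(\F_2\times\F_2)$ fails the local lifting property}, arXiv:2611.31147.

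\bibitem[Roy26b]{Roy26b} J. Roydor, \emph{On local embeddability into $C^*(\F_\infty)$}, arXiv:2611.32364.

\bibitem[Ta03]{Ta03} M. Takesaki, \emph{Theory of operator algebras II}, Springer, 2003.

\bibitem[Tho10]{Tho10} A. Thom, \emph{Examples of hyperlinear groups without factorization property}, Groups Geom. Dyn. \textbf{4} (2010), 195--208.

\bibitem[Voi83]{Voi83} D. Voiculescu, \emph{Asymptotically commuting finite rank unitary operators without commuting approximants}, Acta Sci. Math. (Szeged) \textbf{45} (1983), 429--431.

\end{thebibliography}
}

\end{document}
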